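\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{\LARGE Nonembeddability of automorphism groups of free groups
into $L_1$ and into CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We show that for $n\ge5$ the group $\Out(F_n)$
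admits no quasi-isometric embedding into $L_1$, into the trace class, or
into any metric space of negative type. Its ball of radius $R$ has
$L_1$-distortion at least $c(\log R/\log\log R)^{1/2}$. We also show that
for $n\ge4$ it admits no quasi-isometric embedding into a CAT(0) space or
into a finite product of hyperbolic spaces. For $\Aut(F_n)$ the same
results hold starting one rank earlier.
\medskip

{\small\noindent{\bf Keywords:} automorphism group of a free group;
bi-Lipschitz embedding; CAT(0) space; complex uniform convexity; diamond
graphs; negative type}

\section{Introduction}

Embeddings of finitely generated groups into Banach spaces and into spaces
of nonpositive curvature have been studied since Gromov's essay
\cite{Gro93}. Hyperbolic groups and mapping class groups are well
understood from this point of view, in both cases thanks to embeddings
into products of trees. The outer automorphism group $\Out(F_n)$ of the
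free group of rank $n$ is usually studied by analogy with these two
classes. We show that for embeddings the analogy fails. We begin with
terminology and with the known results.
\medskip

A finitely generated group carries a left-invariant word metric
$|g^{-1}h|$, and $B(R)$ denotes its ball of radius $R$ about the identity.
A map $f$ from the group to a metric space $(Y,d)$ is a {\it
quasi-isometric embedding} if
\begin{equation}\label{E:QI}
a_1|g^{-1}h|-b\le d(f(g),f(h))\le a_2|g^{-1}h|+b
\end{equation}
for some $a_1,a_2>0$, $b\ge0$ and all $g,h$. The {\it distortion} of an
injective map is the product of the Lipschitz constants of the map and of
its inverse. No equivariance is required of any embedding in this paper.

Buyalo, Dranishnikov and Schroeder \cite{BDS07} embedded every hyperbolic
group quasi-isometrically into a finite product of trees. Ostrovskii used
this to obtain the following result.

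\begin{theorem}[\cite{Ost14}]\label{T:Ost} Every word hyperbolic group
embeds with finite distortion into every nonsuperreflexive Banach space,
in particular into $L_1$.
\end{theorem}

Bestvina, Bromberg and Fujiwara \cite{BBF15} embedded mapping class groups
quasi-isometrically into finite products of hyperbolic spaces, and Hume
replaced the factors by trees.

\begin{theorem}[\cite{Hum17}]\label{T:Hume} The mapping class group of a
compact surface embeds quasi-isometrically into a finite product of
simplicial trees, and hence into $L_1$.
\end{theorem}

These results lead to the following questions.

\begin{problem}\label{P:Main} Does $\Out(F_n)$ embed quasi-isometrically
into a finite product of trees, or at least of hyperbolic spaces? Does it
embed quasi-isometrically into $L_1$?
\end{problem}

To the best of our knowledge both questions were open for every $n\ge3$.
In the positive direction, $\Out(F_n)$ is boundary amenable \cite{BGH22},
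so it embeds coarsely into $L_1$. Also, Bestvina and Feighn \cite{BF14}
constructed an action of $\Out(F_n)$ on a finite product of hyperbolic
spaces in which every exponentially growing automorphism has positive
translation length.

The known negative results do not decide Problem~\ref{P:Main}. Gersten's
theorem \cite{Ger94} excludes proper cocompact actions on CAT(0) spaces,
and property (T) \cite{KKN21} excludes unbounded isometric actions on
$L_1$. These are statements about actions: a hyperbolic group with
property (T) still satisfies Theorem~\ref{T:Ost}. The exponential Dehn
function \cite{BV12,HM13} excludes a quasi-isometry with a CAT(0) space,
but not an embedding: Sol has exponential Dehn function and embeds into a
product of two hyperbolic planes. Finally, the Heisenberg group, which is
the standard obstruction to embedding a group into $L_1$ \cite{CK10}, is
not a subgroup of $\Out(F_n)$ \cite{Ali02}.

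We answer the first question in the negative for $n\ge4$, and the second
for $n\ge5$. The main result is Theorem~\ref{T:L1}.

\subsection{Embeddings into products of trees and into CAT(0) spaces}

Our strategy has a parallel in \cite{Ost14}. There a nonelementary hyperbolic
group is kept out of superreflexive spaces by locating a binary tree in
it. The same paper compares binary trees, which detect nonsuperreflexivity
by Bourgain's theorem \cite{Bou86}, with diamond graphs, which detect it
by the theorem of Johnson and Schechtman \cite{JS09}. It shows that the
two obstructions are independent. (Diamond graphs arise from a single edge
by repeatedly replacing every edge with a quadrilateral having that edge
as a diagonal.)

We look in a group for the second obstruction. A tree inside
the group does not prevent an embedding into a product of trees, but
diamonds do. We find the diamonds by iterating the relations used by
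Gersten \cite{Ger94}.

\begin{theorem}\label{T:CAT} Let $\Gamma=\Aut(F_n)$ with $n\ge3$, or
$\Gamma=\Out(F_n)$ with $n\ge4$.\medskip

{\rm(a)} There is no quasi-isometric embedding of $\Gamma$ into a CAT(0)
space or into a finite product of Gromov hyperbolic spaces.\medskip

{\rm(b)} There is $c>0$ such that, for $R\ge2$, every embedding of
$B(R)\subset\Gamma$ into a CAT(0) space has distortion at least
$c\sqrt{\log R}$.
\end{theorem}

The range of $n$ is optimal for $\Aut(F_n)$. Indeed, $\Aut(F_2)$ is
commensurable with the mapping class group of the sphere with five
punctures \cite{DFG82}, so Theorem~\ref{T:Hume} applies to it.

The proof of Theorem~\ref{T:CAT} is in Section~\ref{S:CAT}. The estimate
along the levels of a diamond is that of Newman and Rabinovich
\cite{NR03}, in the self-improving form of \cite{JS09}. Branching flats in
free-by-cyclic groups have also been used by Munro and Petyt \cite{MP24},
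to rule out quasi-isometries with cube complexes.

\subsection{Embeddings into $L_1$ and related spaces}

Diamond graphs embed into $L_1$ with bounded distortion \cite{GNRS04}, so
the second question needs a larger configuration. We use one in which
edges are replaced by squares. A square can be tilted in two independent
directions, and this lets us use the convexity of the norm of $L_1$ along
complex discs.

\begin{definition}\label{D:Cconv} Let $q\ge2$. A complex Banach space $X$
is {\it complex uniformly convex of power type $q$} if there is $\kappa>0$
such that
\begin{equation}\label{E:Cconv}
\max_{|\zeta|\le1}\|x+\zeta y\|^q\ge\|x\|^q+\kappa\|y\|^q
\qquad\text{for all }x,y\in X.
\end{equation}
\end{definition}

Complex $L_1$, which contains real $L_1$ isometrically, has this property
with $q=2$. This goes back to Globevnik \cite{Glo75}, and we include a
proof in Proposition~\ref{P:L1}. By an inequality of Haagerup (see
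\cite{DGT84}), the dual of any $C^*$-algebra also has it with $q=2$. This
covers the trace class.

\begin{theorem}\label{T:L1} Let $\Gamma=\Aut(F_n)$ with $n\ge4$, or
$\Gamma=\Out(F_n)$ with $n\ge5$. Let $X$ be complex uniformly convex of
power type $q$.\medskip

{\rm(a)} There is no quasi-isometric embedding of $\Gamma$ into
$X$.\medskip

{\rm(b)} There is $c>0$ such that, for $R\ge16$, every embedding of
$B(R)\subset\Gamma$ into $X$ has distortion at least
\[c\left(\frac{\log R}{\log\log R}\right)^{1/q}.\]

In particular, both statements hold with $q=2$ for $L_1$ and for the trace
class.
\end{theorem}

Since $L_1$ is not superreflexive, Theorem~\ref{T:Ost} has no analogue for
these groups:

\begin{corollary} The groups in Theorem~\ref{T:L1} are not test-spaces for
superreflexivity in the sense of \cite{Ost14}.
\end{corollary}

Section~\ref{S:L1} contains the proof of Theorem~\ref{T:L1}. The closest
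earlier work known to us is that of Lee and Sidiropoulos \cite{LS11}. They
used two-dimensional analogues of diamond graphs to construct doubling
spaces with large $L_1$-distortion, and obtained a bound of the same form
through the analysis of cuts. Our configuration is different, and our
argument is linear. The smoothing step in it is of the kind used in proofs
of Bourgain's discretization theorem, see \cite{GNS12}.
\medskip

A pseudometric $\rho$ is of {\it negative type} if
$\sum_{i,j}c_ic_j\rho(x_i,x_j)\le0$ for all finite families of points
$x_i$ and real numbers $c_i$ with $\sum_ic_i=0$. The metric of $L_1$ is of
negative type. The converse fails even up to distortion, as the Heisenberg
group shows \cite{CK10,LN06}. So the next result strengthens the $L_1$
case of Theorem~\ref{T:L1}(a).

\begin{theorem}\label{T:Neg} The groups in Theorem~\ref{T:L1} admit no
quasi-isometric embedding into a metric space of negative type.
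\end{theorem}

The proof is in Section~\ref{S:Neg}. For other obstructions to negative
type see Lee and Moharrami \cite{LM10}, and the recent paper
\cite{ACC26} on the planar lamplighter group.
\medskip

A few groups of small rank are left undecided. We do not know whether
$\Out(F_3)$ embeds quasi-isometrically into a CAT(0) space or into a
finite product of hyperbolic spaces. Nor do we know whether $\Out(F_3)$,
$\Aut(F_3)$ or $\Out(F_4)$ embeds quasi-isometrically into $L_1$.

\section{Tilted flats in automorphism groups of free groups}\label{S:Alg}

Here we isolate the only property of $\Aut(F_n)$ and $\Out(F_n)$ that the
proofs use. Let $k\in\{1,2\}$. Denote by $v_1,\dots,v_k$ the standard
basis of $\Z^k$, and put $v_{k+1}=-(v_1+\dots+v_k)$.

\begin{definition}\label{D:System} A {\it Gersten system of rank $k$} in a
finitely generated group $\Gamma$ consists of a homomorphism
$\tau:\Z^k\times\Z\to\Gamma$ and elements
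$\beta_1,\dots,\beta_{k+1}\in\Gamma$ such that

\begin{itemize}
\item[{\bf(1)}] $\beta_j^{-1}\tau(t,0)\beta_j=\tau(t,\langle v_j,t\rangle)$
for all $t\in\Z^k$ and all $j$;

\item[{\bf(2)}] the element $\alpha=\tau(0,1)$ is undistorted, that is,
$|\alpha^m|\ge\lambda m$ for some $\lambda>0$ and all integers $m\ge1$.
\end{itemize}
\end{definition}

For $k=1$ the relations {\bf(1)} are those of \cite{Ger94}. Condition
{\bf(2)} will come from the following result of Alibegovi\'c.

\begin{theorem}[\cite{Ali02}]\label{T:Ali} If $\psi\in\Out(F_n)$ has
infinite order, then $\inf_{m\ge1}|\psi^m|/m>0$.
\end{theorem}

\begin{proposition}\label{P:System} The groups $\Aut(F_n)$ with $n\ge k+2$
and $\Out(F_n)$ with $n\ge k+3$ contain Gersten systems of rank $k$.
\end{proposition}

\begin{proof} Let $a,b_1,\dots,b_{k+1}$ be a basis of $F_{k+2}$. For
$t\in\Z^k$ define an automorphism $\phi_t$ by
\[\phi_t(a)=a,\qquad \phi_t(b_j)=b_ja^{\langle v_j,t\rangle}.\]
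Let $\iota_w$ be the inner automorphism $u\mapsto wuw^{-1}$. We have
$\phi_t\phi_{t'}=\phi_{t+t'}$ and
$\phi_t\iota_w=\iota_{\phi_t(w)}\phi_t$. Taking $w=a$, we see that
$\tau(t,m)=\iota_a^m\phi_t$ is a homomorphism. Taking $w=b_j$, we get
\[\phi_t\iota_{b_j}=\iota_{b_j}\iota_a^{\langle v_j,t\rangle}\phi_t.\]
This is condition {\bf(1)} with $\beta_j=\iota_{b_j}$.

For $n\ge k+2$, extend these automorphisms to $F_n$ by letting them fix
the additional generators. Condition {\bf(1)} then holds in $\Aut(F_n)$
and in $\Out(F_n)$.

Suppose $n\ge k+3$, and let $c$ be one of the additional generators. The
word $\alpha^m(b_1c)=a^mb_1a^{-m}c$ is cyclically reduced of length
$2m+2$. Hence $\alpha$ has infinite order in $\Out(F_n)$, and
Theorem~\ref{T:Ali} gives {\bf(2)} in that group. For $n\ge k+2$, adding a
fixed generator defines a homomorphism $\Aut(F_n)\to\Out(F_{n+1})$. It is
Lipschitz, and the image of $\alpha$ is undistorted. So {\bf(2)} holds in
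$\Aut(F_n)$ as well.
\end{proof}

We shall prove Theorem~\ref{T:CAT} for every finitely generated group with
a Gersten system of rank $1$, and Theorems~\ref{T:L1} and \ref{T:Neg} for
every finitely generated group with a Gersten system of rank $2$.

A change of the generating set affects only the constants in these
theorems. We therefore assume that the generating set contains all
$\beta_j$ and the $\tau$-images of the standard basis of $\Z^{k+1}$. Then
$|\tau(p)|\le|p|_1$, where $|\cdot|_1$ is the $\ell_1$-norm. Condition
{\bf(1)} will be used in the following form: for $g\in\Gamma$ and
$t\in\Z^k$,
\begin{equation}\label{E:Tilt}
g\,\tau(t,\langle v_j,t\rangle)=g'\tau(t,0)\,\beta_j,
\qquad\text{where } g'=g\beta_j^{-1}.
\end{equation}
Thus each of the $k+1$ tilted copies of $\Z^k$ through $g$ runs at
distance at most $1$ from an untilted copy. The untilted copy lies in
another coset of $\tau(\Z^{k+1})$, where it can be tilted again.

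\begin{definition}\label{D:Adm} Let $D\ge1$. A map $f$ from a subset of
$\Gamma$ to a metric space $(Y,d)$ is {\it $D$-admissible} if it is
$D$-Lipschitz and
\[d(f(g),f(g\alpha^m))\ge m\]
whenever $m\ge D$ is an integer and $g$, $g\alpha^m$ are in the domain of
$f$.
\end{definition}

\begin{observation}\label{O:Adm} After the metric of $Y$ is multiplied by
a suitable constant, an embedding of distortion $A$ becomes
$(A/\lambda)$-admissible, and a quasi-isometric embedding of $\Gamma$
becomes $D$-admissible for some $D$.
\end{observation}

For the first statement, normalize so that
$|g^{-1}h|\le\lambda\, d(f(g),f(h))\le A|g^{-1}h|$. For the second, note
that a map satisfying \eqref{E:QI} is $(a_2+b)$-Lipschitz, and multiply
the metric by $2/(a_1\lambda)$.

\section{Diamonds prevent embeddings into CAT(0) spaces}\label{S:CAT}

\begin{proof}[Proof of Theorem~\ref{T:CAT}] All the targets in the theorem
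satisfy, for some $\eta\ge0$ and all points $y_1,y_2,y_3,y_4$, the
inequality
\begin{equation}\label{E:Quad}
\left(d(y_1,y_3)^2+d(y_2,y_4)^2\right)^{1/2}\le
\Big(\sum_{i=1}^4d(y_i,y_{i+1})^2\Big)^{1/2}+\eta,
\end{equation}
where $y_5=y_1$. For CAT(0) spaces it holds with $\eta=0$. Indeed, it
holds in the Euclidean plane, and every quadruple in a CAT(0) space has a
planar comparison quadruple with the same sides and with diagonals at
least as long \cite[Proposition II.1.11]{BH99}.

Now consider a $\delta$-hyperbolic space. Let $d_1,d_2$ be the diagonals
and $s_i=d(y_i,y_{i+1})$ the sides. After a cyclic relabeling, the
four-point condition gives $d_1+d_2\le s_1+s_3+2\delta$. The triangle
inequality gives $|d_1-d_2|\le s_2+s_4$. Therefore
\[2(d_1^2+d_2^2)\le(s_1+s_3+2\delta)^2+(s_2+s_4)^2,\]
which implies \eqref{E:Quad} with $\eta=\sqrt2\,\delta$. By Minkowski's
inequality, \eqref{E:Quad} passes, with a larger $\eta$, to finite
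products with the $\ell_2$-metric. The other usual product metrics are
bilipschitz equivalent to this one.
\medskip

Let $\Gamma$ have a Gersten system of rank $1$. Let $f:B(R)\to Y$ be
$D$-admissible, where $Y$ satisfies \eqref{E:Quad}. Put
\[\phi=\tau(1,0),\qquad\phi_1=\tau(1,1),\qquad\phi_2=\tau(1,-1).\]
These elements commute, $\phi_1\phi_2=\phi^2$, and
$\phi_1=\phi_2\alpha^2$. Define
\[V_r(g)=\frac1r\,d\big(f(g),f(g\phi^r)\big)\le D,
\qquad r_0=\lceil12D^2+3D\eta\rceil.\]

\begin{lemma}\label{L:Diamond} Let $r\ge r_0$ be an integer and let
$|g|+4r\le R$. Then there is $g'$ with $|g'|\le|g|+3r$ and
\[V_r(g')^2\ge V_{2r}(g)^2+\tfrac12.\]
\end{lemma}

\begin{proof} Apply \eqref{E:Quad} to the images of the points
\[g,\qquad g\phi_1^r,\qquad g\phi^{2r},\qquad g\phi_2^r.\]
One diagonal has length $2rV_{2r}(g)$. The other has length at least $2r$,
because $g\phi_1^r=g\phi_2^r\alpha^{2r}$.

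The longest side joins $f(h)$ to $f(h\phi_j^r)$, for some $j\in\{1,2\}$
and some $h\in\{g,g\phi_1^r,g\phi_2^r\}$. Let $g'=h\beta_j^{-1}$, so that
$|g'|\le|g|+2r+1\le|g|+3r$. By \eqref{E:Tilt}, this side has length at
most $rV_r(g')+2D$. Hence
\[\left(V_{2r}(g)^2+1\right)^{1/2}\le V_r(g')+\ep,
\qquad\text{where }\ep=\frac{2D+\eta/2}{r}\le\frac1{6D}.\]
Square this inequality and use $2\ep V_r(g')+\ep^2\le3D\ep\le\frac12$.
\end{proof}

The lemma replaces a segment $(g,g\phi^{2r})$ by a quadrilateral whose
sides are, up to bounded error, segments of the same kind and half the
length. Repeating it amounts to descending the levels of a diamond graph.

Suppose that $R\ge2^{J+2}r_0$. Starting from the identity, we can apply
the lemma successively with $r=2^{J-1}r_0,\dots,2r_0,r_0$. This gives
$J/2\le D^2$. The value $J=\lfloor2D^2\rfloor+1$ is therefore impossible,
and so
\[R<2^{2D^2+3}\lceil12D^2+3D\eta\rceil.\]
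In particular, no admissible map is defined on all of $\Gamma$. For
$\eta=0$ we also get $\log R\le CD^2$ with an absolute constant $C$. By
Observation~\ref{O:Adm}, this proves (a) and (b).
\end{proof}

\section{Tilted squares prevent embeddings into $L_1$}\label{S:L1}

\begin{proof}[Proof of Theorem~\ref{T:L1}] Let $\Gamma$ have a Gersten
system of rank $2$, let $X$ satisfy \eqref{E:Cconv}, and let
$f:B(R)\to X$ be $D$-admissible. We shall follow the previous proof, with
the quantity $V_r$ replaced by a mean complex derivative over a square.

Let $\omega=e^{2\pi i/3}$. The real-linear map
$(v',v'')\mapsto v'+\omega v''$ sends $v_j$ to $\omega^{j-1}$ for
$j=1,2,3$. For $\Phi:\{0,\dots,s\}^2\to X$ define
\[\nabla_s\Phi=\frac1{s^2}\sum_{t\in\{0,\dots,s-1\}^2}
\Big[\big(\Phi(t+v_1)-\Phi(t)\big)+\omega\big(\Phi(t+v_2)-\Phi(t)\big)\Big].\]
The operator $\nabla_s$ is linear. It sends an affine map
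$t\mapsto u_0+t_1u_1+t_2u_2$ to $u_1+\omega u_2$. Since the sums
telescope,
\begin{equation}\label{E:Tel}
\|\nabla_s\Phi\|\le\frac4s\,\max_t\|\Phi(t)\|.
\end{equation}
Put
\[M_s(g)=\nabla_s\big[t\mapsto f(g\tau(t,0))\big].\]
The Lipschitz condition gives $\|M_s(g)\|\le2D$.

Let $\gamma=\kappa4^{-q}/2$. Let $K$ be the least positive integer for
which $\ep:=132D/K$ satisfies
\begin{equation}\label{E:K}
\ep\le1\qquad\text{and}\qquad 2q(3D)^{q-1}\ep\le\gamma.
\end{equation}
Then $132D\le K\le C_1D^q$, where $C_1$ depends only on $q$ and $\kappa$.

\begin{lemma}\label{L:Step} Let $s\ge K$ be an integer, let $\ell=K^3s$,
and let $|g|+3\ell\le R$. Then there is $g'$ with $|g'|\le|g|+3\ell$ for
which $M_s(g')$ is defined and
\[\|M_s(g')\|^q\ge\|M_\ell(g)\|^q+\gamma.\]
\end{lemma}

\begin{proof} We use two intermediate scales, $r=Ks$ and $h=K^2s$, and the
sets
\[Q=\{0,\dots,r-1\}^3,\qquad
P=\{0,\dots,\ell-1\}^2\times\{0,\dots,h-1\}.\]
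Since $2\ell+h+3r+4s+2\le3\ell$, all group elements below lie in
$gB(3\ell)\subset B(R)$.
\medskip

{\it Smoothing.} For $p\in\Z^3$ let
\[F(p)=f(g\tau(p)),\qquad G(p)=\frac1{r^3}\sum_{u\in Q}F(p+u).\]
The map $F$ is $D$-Lipschitz for the $\ell_1$-norm, so
\begin{equation}\label{E:Close}
\|G(p)-F(p)\|\le3Dr.
\end{equation}
Write $\Delta_iG(p)=G(p+e_i)-G(p)$, where $e_1,e_2,e_3$ is the standard
basis of $\Z^3$. The vector $r\Delta_iG(p)$ is the average of
$F(p+u+re_i)-F(p+u)$ over those $u\in Q$ with $u_i=0$. Hence $\Delta_iG$
is $(2D/r)$-Lipschitz. Walking from $p$ to $p+w$ in $|w|_1$ unit steps, we
obtain
\begin{equation}\label{E:Taylor}
\Big\|G(p+w)-G(p)-\sum_{i=1}^3w_i\,\Delta_iG(p)\Big\|
\le\frac{2D}r\,|w|_1^2.
\end{equation}
Define
\[x(p)=\Delta_1G(p)+\omega\,\Delta_2G(p),\qquad y(p)=\Delta_3G(p).\]

{\it Tilting.} Let
\[L=\max\big\{\|M_s(g\tau(p+u)\beta_j^{-1})\|:\
p\in P,\ u\in Q,\ j=1,2,3\big\}.\]
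Fix $p\in P$ and $j$, and consider
\[T=\nabla_s\big[t\mapsto G\big(p+(t,\langle v_j,t\rangle)\big)\big].\]
We estimate $T$ in two ways.

First, $T$ is the average over $u\in Q$ of the vectors
\[\nabla_s\big[t\mapsto
f\big(g\tau(p+u)\,\tau(t,\langle v_j,t\rangle)\big)\big].\]
By \eqref{E:Tilt}, the map in brackets differs by at most $D$ at every
point from the map defining $M_s(g\tau(p+u)\beta_j^{-1})$. So
\eqref{E:Tel} gives
\[\|T\|\le L+\frac{4D}s\le L+\frac{4D}K.\]

Second, apply \eqref{E:Taylor} with $w=(t,\langle v_j,t\rangle)$, for which
$|w|_1\le4s$. It shows that the map defining $T$ is within $32Ds/K$ of the
affine map
\[t\mapsto G(p)+t_1\Delta_1G(p)+t_2\Delta_2G(p)
+\langle v_j,t\rangle\Delta_3G(p).\]
The operator $\nabla_s$ sends this affine map to $x(p)+\omega^{j-1}y(p)$.
By \eqref{E:Tel},
\[\|T-x(p)-\omega^{j-1}y(p)\|\le\frac{128D}K.\]

Together the two estimates give
\[\|x(p)+\omega^{j-1}y(p)\|\le L+\ep,\qquad j=1,2,3.\]
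The triangle with vertices $1,\omega,\omega^2$ contains the disc of radius
$\frac12$ about $0$. By convexity of the norm,
$\|x(p)+\zeta y(p)/2\|\le L+\ep$ for all $|\zeta|\le1$. Now
\eqref{E:Cconv} yields
\begin{equation}\label{E:Point}
\|x(p)\|^q+\kappa2^{-q}\|y(p)\|^q\le(L+\ep)^q,\qquad p\in P.
\end{equation}

{\it Averaging.} The average of $x(p)$ over $P$ equals
\[\frac1h\sum_{m=0}^{h-1}\nabla_\ell\big[t\mapsto G(t,m)\big].\]
For $0\le m<h$, \eqref{E:Close} gives
$\|G(t,m)-F(t,0)\|\le3Dr+Dh\le2Dh$. By \eqref{E:Tel}, this average is
within $8Dh/\ell\le\ep$ of $M_\ell(g)$. Hence the average of $\|x(p)\|$
over $P$ is at least $\|M_\ell(g)\|-\ep$.

For each $t\in\{0,\dots,\ell-1\}^2$, admissibility and \eqref{E:Close}
give
\[\sum_{m=0}^{h-1}\|y(t,m)\|\ge\|G(t,h)-G(t,0)\|\ge h-6Dr\ge\frac h2.\]
Hence the average of $\|y(p)\|$ over $P$ is at least $\frac12$.

Averaging \eqref{E:Point} over $P$ and using Jensen's inequality, we get
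\[\big(\|M_\ell(g)\|-\ep\big)_+^q+2\gamma\le(L+\ep)^q.\]
Both $L$ and $\|M_\ell(g)\|$ are at most $2D$, and the function
$u\mapsto u^q$ is $q(3D)^{q-1}$-Lipschitz on $[0,3D]$. So \eqref{E:K}
implies $L^q\ge\|M_\ell(g)\|^q+\gamma$. It remains to take for $g'$ an
element at which the maximum defining $L$ is attained.
\end{proof}

Let $s_i=K^{3i+1}$, and suppose that $R\ge4s_J$ for some $J\ge1$. Since
$3(s_0+\dots+s_J)\le4s_J$, we can start from the identity and apply
Lemma~\ref{L:Step} successively with $s=s_{J-1},\dots,s_0$. The last step
produces an element $g$ with
\[J\gamma\le\|M_{s_0}(g)\|^q\le(2D)^q.\]
This is impossible for $J=\lfloor(2D)^q/\gamma\rfloor+1$. For this $J$ we
therefore have $R<4K^{3J+1}$, and so
\begin{equation}\label{E:Final}
\log R\le C_2D^q\log(2D),
\end{equation}
where $C_2$ depends only on $q$ and $\kappa$.

In particular, no admissible map is defined on all of $\Gamma$, which
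proves (a) by Observation~\ref{O:Adm}. For (b), either $D\ge\log R$, or
$\log(2D)\le2\log\log R$ and \eqref{E:Final} gives
$D^q\ge\log R/(2C_2\log\log R)$. In both cases Observation~\ref{O:Adm}
yields the stated bound.
\end{proof}

The following fact is well known. We give the short proof so that the
$L_1$ case of Theorem~\ref{T:L1} is self-contained.

\begin{proposition}\label{P:L1} Complex $L_1$ satisfies \eqref{E:Cconv}
with $q=2$ and $\kappa=\frac14$.
\end{proposition}

\begin{proof} We first check that for complex numbers $x,y$,
\begin{equation}\label{E:Scalar}
\frac14\sum_{m=0}^3|x+i^my|\ge\Big(|x|^2+\frac{|y|^2}4\Big)^{1/2}.
\end{equation}
After a rotation, $x\ge0$. Write $y=y_1+iy_2$ with $y_1,y_2$ real. The
triangle inequality in $\R^2$ gives
\[|x+y|+|x-y|\ge2(x^2+y_2^2)^{1/2},\qquad
|x+iy|+|x-iy|\ge2(x^2+y_1^2)^{1/2}.\]
One more application shows that the left-hand side of \eqref{E:Scalar} is
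at least $\big(x^2+\frac14(|y_1|+|y_2|)^2\big)^{1/2}$. This proves
\eqref{E:Scalar}.

For $x,y\in L_1$, integrate \eqref{E:Scalar} and use the triangle
inequality for $\R^2$-valued integrals. We get
\[\max_m\|x+i^my\|_1\ge\int\Big(|x|^2+\frac{|y|^2}4\Big)^{1/2}
\ge\Big(\|x\|_1^2+\frac{\|y\|_1^2}4\Big)^{1/2}.\qedhere\]
\end{proof}

\section{Metrics of negative type}\label{S:Neg}

In a metric space we cannot average the map, so we average the metric
instead. We need two classical results.

The first is the Markov--Kakutani theorem: commuting continuous affine
self-maps of a nonempty compact convex subset of a locally convex space
have a common fixed point.

The second is L\'evy's representation \cite{BDK66}, see also
\cite[Chapter 8]{BL00}. Let $N$ be a seminorm on $\R^3$ for which
$N(p-p')$ is of negative type. Then there is a finite positive measure
$\mu$ on the unit sphere such that
\begin{equation}\label{E:Levy}
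N(p)=\int|\langle p,\theta\rangle|\,d\mu(\theta).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:Neg}] Let $\Gamma$ have a Gersten
system of rank $2$. Assume that $f$ is a $D$-admissible map from $\Gamma$
to a metric space of negative type. For $g\in\Gamma$ define a pseudometric
on $\Z^3$ by
\[\rho_g(p,p')=d\big(f(g\tau(p)),f(g\tau(p'))\big).\]
Let $\cR$ be the closed convex hull of $\{\rho_g\}_{g\in\Gamma}$ in the
topology of pointwise convergence. Every $\sigma\in\cR$ is a pseudometric
of negative type, and satisfies
\begin{equation}\label{E:Bounds}
\sigma(p,p')\le D|p-p'|_1,\qquad
\sigma(p,p+me_3)\ge m\quad\text{for integers }m\ge D.
\end{equation}
In particular, $\cR$ is compact. Translations of $\Z^3$ preserve $\cR$,
because $\rho_g(p+u,p'+u)=\rho_{g\tau(u)}(p,p')$. By the Markov--Kakutani
theorem, the compact set $\cR_0$ of translation-invariant elements of
$\cR$ is nonempty.

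For $\sigma\in\cR_0$ the function $\sigma(0,\cdot)$ is even and
subadditive. Hence
\[N_\sigma(p):=\lim_{m\to\infty}\frac{\sigma(0,mp)}m
=\inf_{m\ge1}\frac{\sigma(0,mp)}m\]
extends to a seminorm on $\R^3$. This seminorm is of negative type, and
$N_\sigma(e_3)\ge1$ by \eqref{E:Bounds}.

\begin{lemma}\label{L:Transfer} For every $\sigma\in\cR_0$ and
$j\in\{1,2,3\}$ there is $\widetilde\sigma\in\cR_0$ such that
\[N_{\widetilde\sigma}(t,0)\ge N_\sigma(t,\langle v_j,t\rangle)
\qquad\text{for all }t\in\Z^2.\]
\end{lemma}

\begin{proof} For $\rho,\rho'\in\cR$, call $\rho'$ a {\it neighbor} of
$\rho$ if
\[\Big|\rho'\big((t,0),(t',0)\big)
-\rho\big((t,\langle v_j,t\rangle),(t',\langle v_j,t'\rangle)\big)\Big|\le2D
\qquad\text{for all }t,t'\in\Z^2.\]
The pairs $(\rho,\rho')$ with this property form a compact convex set. By
\eqref{E:Tilt}, $\rho_{g\beta_j^{-1}}$ is a neighbor of $\rho_g$. So the
elements of $\cR$ that have a neighbor form a compact convex set
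containing every $\rho_g$, and this set must be $\cR$.

Since $\sigma$ is translation-invariant, the nonempty compact convex set
of its neighbors is preserved by $\Z^2\times\{0\}$. By the
Markov--Kakutani theorem, $\sigma$ has a neighbor $\sigma'$ that is
invariant under $\Z^2\times\{0\}$. For $p\in\Z^3$ with third coordinate
$p_3$, for $t\in\Z^2$ and for $m\ge1$, we have
\[\begin{split}
m\,\sigma'\big(p,p+(t,0)\big)&\ge\sigma'\big(p,p+(mt,0)\big)\\
&\ge\sigma'\big(0,(mt,0)\big)-2D|p_3|\\
&\ge\sigma\big(0,m(t,\langle v_j,t\rangle)\big)-2D-2D|p_3|.
\end{split}\]
Dividing by $m$ and letting $m\to\infty$, we obtain
\begin{equation}\label{E:AllSheets}
\sigma'\big(p,p+(t,0)\big)\ge N_\sigma(t,\langle v_j,t\rangle)
\qquad\text{for all }p\in\Z^3,\ t\in\Z^2.
\end{equation}
The elements of $\cR$ satisfying \eqref{E:AllSheets} thus form a nonempty
compact convex set, which is preserved by all translations. It contains
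some $\widetilde\sigma\in\cR_0$. Apply \eqref{E:AllSheets} to
$\widetilde\sigma$ with $mt$ in place of $t$, divide by $m$, and let
$m\to\infty$.
\end{proof}

Consider on $\cR_0$ the functional
\[\Psi(\sigma)=\sum_{t\in\Z^2}2^{-|t|_1}N_\sigma(t,0).\]
Each term is an infimum of continuous functions of $\sigma$, and the
series converges uniformly by \eqref{E:Bounds}. So $\Psi$ is upper
semicontinuous and attains its maximum at some $\sigma\in\cR_0$. Write
$N=N_\sigma$. By Lemma~\ref{L:Transfer} and maximality,
\begin{equation}\label{E:Max}
\sum_{t\in\Z^2}2^{-|t|_1}N(t,\langle v_j,t\rangle)\le
\sum_{t\in\Z^2}2^{-|t|_1}N(t,0),\qquad j=1,2,3.
\end{equation}
On the other hand, $v_1+v_2+v_3=0$, so convexity gives
\begin{equation}\label{E:Flat}
N(t,0)\le\frac13\sum_{j=1}^3N(t,\langle v_j,t\rangle).
\end{equation}
By \eqref{E:Max}, equality holds in \eqref{E:Flat} for every $t\in\Z^2$.
By homogeneity and continuity it holds for every $t\in\R^2$.

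Represent $N$ in the form \eqref{E:Levy}, and write
$\theta=(\theta',\theta_3)$ with $\theta'\in\R^2$. For each $t\in\R^2$ the
function
\[\theta\mapsto\frac13\sum_{j=1}^3
\big|\langle t,\theta'\rangle+\theta_3\langle v_j,t\rangle\big|
-|\langle t,\theta'\rangle|\]
is continuous and nonnegative, and its $\mu$-integral is zero. It
therefore vanishes on the support of $\mu$.

Given $\theta$ in this support, choose $t\ne0$ orthogonal to $\theta'$.
Then $\theta_3\langle v_j,t\rangle=0$ for all $j$. Since the vectors $v_j$
span $\R^2$, we get $\theta_3=0$. Consequently $N(e_3)=0$, which
contradicts $N(e_3)\ge1$. By Observation~\ref{O:Adm}, the theorem follows.
\end{proof}

\end{document}
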